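\documentclass[twoside,reqno]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BUsix}{BU\langle 6\rangle}
\DeclareMathOperator{\res}{res}
\begin{document}
\title{Coherence of multiplicative operations in complex cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine which multiplicative operations $MU\rightarrow MU$ lift to
maps of $\EE_n$-ring spectra for $n=3$, $4$ and $\infty$. For $n=3$ and
$n=4$ the answer is one and the same system of congruences between the
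images of the complex projective spaces. Quillen's idempotent satisfies
these congruences and is therefore an $\EE_4$-map. We also prove that
there is no $\EE_5$-map from $BP$ to $MU_{(p)}$. Consequently, at every
prime, $BP$ splits off $MU_{(p)}$ as an $\EE_n$-ring spectrum if and only
if $n\leq 4$.
\end{abstract}
\maketitle

\section{Introduction}
The aim of this paper is to find out how much commutativity a
multiplicative operation in complex cobordism can preserve. Lazarev
\cite{Laz} proved that every such operation $MU\rightarrow MU$ has a
canonical $A_\infty$-lift, and deduced that $BP$ is an $A_\infty$-retract
of $MU_{(p)}$. Chadwick and Mandell \cite{CM} showed that every operation
lifts to an $\EE_2$-map and that some do not lift to $\EE_4$-maps.
Basterra and Mandell \cite{BM2} constructed an $\EE_4$-splitting of $BP$
off $MU_{(p)}$ and asked whether Quillen's idempotent can be used for it.
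In the other direction, there is no $\EE_\infty$-map
$BP\rightarrow MU_{(p)}$ by Hu, Kriz and May \cite{HKM}, and no
$\EE_{2p+3}$-map $MU\rightarrow BP$ by Lawson \cite{Law} and Senger
\cite{Sen}. These results leave the existence of an $\EE_n$-splitting
undecided for $5\leq n\leq 2p+2$.

Our first main result (Theorem \ref{four}) says that an operation $f$
lifts to an $\EE_3$-map if and only if it lifts to an $\EE_4$-map, and
that this happens exactly when for each prime $p$ there is a $w$ with
\[f_*[\CP^{pk-1}]\equiv w^k\,\psi\bigl(f_*[\CP^{k-1}]\bigr)
\mod (pk)^2\qquad\text{for all }k\geq 1.\]
The congruences are taken in the $p$-adic $K$-homology of the target and
$\psi$ is its lift of Frobenius. The target may be $MU$, or any Landweber
exact commutative $S$-algebra with even homotopy groups.

The second result (Theorem \ref{infty}) describes the operations
$MU\rightarrow MU$ which lift to $\EE_\infty$-maps. All of them are
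induced by infinite loop self-maps of $BU$.

The third result (Theorem \ref{BP}) settles the splitting problem for all
$n$ and all primes. Quillen's idempotent is an $\EE_4$-map, which answers
the question of Basterra and Mandell, and no $\EE_5$-structure on $BP$
admits an $\EE_5$-map to $MU_{(p)}$. The bound does not grow with $p$. This
should be compared with the announcement of D.~J.~Lee \cite{Lee} that $BP$
is an $\EE_{\max(5,2p-3)}$-algebra over $MU$.

We do not obtain a description of all the operations which lift to
$\EE_n$-maps when $5\leq n<\infty$.

Section 2 contains the results that we quote and Section 3 a calculation
with power series. The three theorems are proved in Sections 4, 5 and 6.

{\it Notations.} We write $Mult(MU,E)$ for the set of homotopy classes of
homotopy multiplicative maps and $[MU,E]_n$ for the set of homotopy classes
of $\EE_n$-ring maps. A commutative $S$-algebra is the same as an
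$\EE_\infty$-ring spectrum. Its spectrum of units is $gl_1E$, with connected
cover $sl_1E$, and $SL_1E=\Omega^\infty sl_1E$. An element
$f\in Mult(MU,E)$ is equivalent to a complex orientation
$x_f\in E^2(\CP^\infty)$, and we put
\[a_k(f)=f_*[\CP^{k-1}]\in E_{2k-2}.\]
Periodic complex $K$-theory is denoted by $K$ and its $1$-connected cover by
$bu$. The deloopings of $BU$ are $B^nBU=\Omega^\infty\Sigma^nbu$, so that
$B^2BU=BSU$ and $B^4BU=\BUsix$. We write $q\in K^0(\CP^\infty)$ for the
class of the canonical line bundle. The even cohomology groups of a
$K$-algebra are identified with one another by the Bott class.

\section{Orientations, units and bar constructions}
Here we state the known results on which the paper relies. The first one is
due to Chadwick and Mandell \cite{CM}, and to May, Quinn and Ray \cite{May}
for $n=\infty$.

\begin{theorem}\label{thom}
Let $E$ be a commutative $S$-algebra and $g:MU\rightarrow E$ an
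$\EE_n$-map, $1\leq n\leq\infty$. The Thom diagonal defines a bijection
$\gamma\mapsto g\cdot\gamma$ from homotopy classes of $n$-fold loop maps
$BU\rightarrow SL_1E$ to $[MU,E]_n$, and
$x_{g\cdot\gamma}=x_g\cdot\gamma|_{\CP^\infty}$. If $E_*$ is concentrated in
even degrees then $[MU,E]_4$ is not empty.
\end{theorem}

The last statement rests on the fact that the integral homology of $\BUsix$
is free and concentrated in even degrees (see \cite{AHS}), which we also
use. The loop map corresponding to $f\in[MU,E]_n$ will be denoted by $f/g$.

Suppose that $E_*$ is even and torsion free, and let $z$ be the standard
generator of $H^2(\CP^\infty;\QQ)$. Rationally we have
\begin{equation}\label{log}
z=\sum_{k\geq1}a_k(f)\frac{x_f^k}{k},\qquad
\log\frac{x_f}{z}=\sum_{k\geq1}\beta_k(f)\frac{z^k}{k!}.
\end{equation}
The first formula is Mishchenko's and the second one defines
$\beta_k(f)\in E_{2k}\otimes\QQ$. By the splitting principle the logarithm
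of the characteristic class $f/g$ is $\sum(\beta_k(f)-\beta_k(g))ch_k$.
Hence
\begin{equation}\label{pi}
f/g\text{ sends the generator of }\pi_{2k}BU\text{ to }
\beta_k(f)-\beta_k(g).
\end{equation}

The Todd orientation $\tau:MU\rightarrow K$, with $x_\tau=q-1$, is an
$\EE_\infty$-map by Joachim \cite{Joa}. The next theorem is the height one
case of Rezk's formula for the logarithm \cite{Rez}.

\begin{theorem}\label{rezk}
Let $R$ be a $p$-complete commutative $K$-algebra with even torsion free
homotopy. Power operations give the rings $R^0(X)$ a natural endomorphism
$\psi$ which lifts Frobenius and extends the Adams operation $\psi^p$ on
$K^0(X)$. There is a map of spectra $\ell:gl_1R\rightarrow R$ such that for
a finite complex $X$ and a unit $u\in R^0(X)$
\[\ell(u)=\frac1p\log\frac{u^p}{\psi(u)}.\]
\end{theorem}

Finally, let $C$ be an augmented $\EE_n$-algebra over a commutative
$S$-algebra $R$, where $n\geq2$, and put $BC=R\wedge_CR$. For the following
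properties see \cite{BM1}, \cite[Section 3]{BM2} and
\cite[Section 5.2]{Lur}.

\begin{theorem}\label{bar}
The bar construction $BC$ is an augmented $\EE_{n-1}$-algebra with a
multiplicative diagonal $BC\rightarrow BC\wedge_RBC$. It is natural,
commutes with base change, and takes $R\wedge X_+$ to $R\wedge BX_+$ for a
connected infinite loop space $X$. The suspension $\sigma$, a natural
$R_*$-linear map of degree one between the augmentation ideals of $\pi_*C$
and $\pi_*BC$, annihilates products and has primitive values.

For $R=H\FF_p$ there is a spectral sequence of Hopf algebras
$Tor^{\pi_*C}(\FF_p,\FF_p)\Rightarrow\pi_*BC$. If moreover $n\geq5$ and $t$
has degree $2m>0$, then $(\sigma^2t)^p=\pm\sigma^2Q^{m+1}t$. Here $Q^r$ is
the Dyer-Lashof operation of degree $2r(p-1)$.
\end{theorem}

\section{Residues in rings with a lift of Frobenius}
This section is purely algebraic. Let $A$ be a $p$-complete torsion free
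commutative ring with an endomorphism $\psi$ lifting Frobenius. Put
$q=1+T$, $z=\log q$ and $D=d/dz=q\,d/dT$.

\begin{lem}\label{cocycle}
Let $H\in T^2A[1/p][[T]]$ and suppose that $H(q_1q_2)-H(q_1)-H(q_2)$ belongs
to $A[[T_1,T_2]]$. Then $H=\lambda z+G$ with $\lambda\in A$ and
$G\in A[[T]]$.
\end{lem}
\begin{proof}
Suppose that the coefficients of $H-\lambda z$ in degrees less than $n$ lie
in $A$, and let $h$ be the coefficient of $T^n$. The hypothesis is not
affected by subtracting $\lambda z$ or a polynomial over $A$. Therefore
$h((T_1+T_2)^n-T_1^n-T_2^n)$ has coefficients in $A$. It follows that
$h\in A$ unless $n=p^r$, in which case $ph\in A$. The series $p^{r-1}z$ is
integral below degree $p^r$ and its coefficient in degree $p^r$ is
$\pm1/p$. So in the second case we can make $h$ integral by adding an
element of $p^{r-1}A$ to $\lambda$. We start with $n=2$ and $\lambda=0$. The
successive values of $\lambda$ converge and their limit has the required
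property.
\end{proof}

Let $\OO$ be the $p$-adic completion of $A[[T]][T^{-1}]$. Setting
$\psi(q)=q^p$ extends $\psi$ to a lift of Frobenius on $A[[T]]$ and on
$\OO$, and $D\psi=p\psi D$. For a unit $g\in\OO$ put
$\ell(g)=\frac1p\log(g^p/\psi g)\in\OO$. Then $\ell$ takes products to sums
and
\begin{equation}\label{dl}
D\ell(g)=Dg/g-\psi(Dg/g).
\end{equation}
For $g\in\OO$ let $\res g$ be the residue of $g\,dz$, that is, the
coefficient of $T^{-1}$ in $g/q$. Note that $\res Dg=0$.

\begin{lem}\label{res}
\begin{enumerate}
\item $\res\psi(g)=\psi(\res g)$ for all $g\in\OO$.
\item If $\delta\in D\OO$ and $x$ is a unit then $\res(x^{-n}\delta)\in nA$.
\item $\ell(T)\in D\OO$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Both sides are $\psi$-semilinear and $p$-adically continuous, and they
vanish on $A[[T]]$. So we may take $g=T^nDT$ with $n<0$. If $n\neq-1$ then
nonzero multiples of $g$ and $\psi(g)$ lie in $D\OO$ and both sides vanish.
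If $n=-1$ then both sides equal $1$ by (\ref{dl}).

(2) This follows from $x^{-n}DG=D(x^{-n}G)+nGx^{-n-1}Dx$.

(3) We may assume that $A=\ZZ_p$. Then $\OO$ is free over $\psi(\OO)$ on
$1,q,\ldots,q^{p-1}$. The norm of $T$ is $\pm\psi(T)$, so the norm of
$T^p/\psi(T)$ is $\pm1$ and the trace of $\ell(T)$ is zero. This means that
$\ell(T)=\sum_{i=1}^{p-1}q^i\psi(g_i)$ for some $g_i\in\OO$. Now
$D(q^i\psi(g))=q^i\psi(ig+pDg)$, and the operator $i+pD$ is invertible for
$0<i<p$.
\end{proof}

\begin{prop}\label{cong}
Let $u\in1+TA[[T]]$ and $x=Tu$, and write $z=\sum a_kx^k/k$. Suppose that
$\ell(u)=\lambda+DG$ with $\lambda\in A$ and $G\in A[[T]]$. Then there is a
$w\in1+pA$ such that
\[a_{pk}\equiv w^k\psi(a_k)\mod(pk)^2A\qquad\text{for all }k\geq1.\]
\end{prop}
\begin{proof}
We first choose $w\in1+pA$ with $\frac1p\log w=-\lambda$. For odd $p$ we take
$w=\exp(-p\lambda)$.

Let $p=2$; in this paragraph congruences are modulo $2$ unless indicated
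otherwise. Note that $D^2\equiv D$ and
$\frac12\log(1+2\eta)\equiv\eta+\eta^2$. Write $u^2/\psi(u)=1+2\eta$,
$\zeta=Du/u$ and $\nu=\eta+\zeta$. Then $D\zeta\equiv\zeta+\zeta^2$, and
(\ref{dl}) gives $D\eta\equiv\zeta+\zeta^2$. Hence $D\nu\equiv0$ and
$\ell(u)\equiv\nu+\nu^2+D\zeta$. So modulo $2$ the series
$\nu+\nu^2-\lambda$ lies both in the kernel and in the image of the
idempotent $D$, and therefore vanishes. Let $\nu_0$ be the constant term of
$\nu$. Then $\nu_0+\nu_0^2\equiv\lambda$, and $\nu-\nu_0$ is an idempotent
modulo $2$ without constant term, so $\nu\equiv\nu_0$. By Hensel's lemma
there is a $b\in A$ with $b\equiv\nu_0+1$ and $\frac12\log(1+2b)=-\lambda$.
We take $w=1+2b$. Since $T^2/\psi(T)\equiv1+2(1+DT/T)$ modulo $4$, this
choice gives
\begin{equation}\label{two}
wx^2/\psi(x)\equiv1+2Dx/x\mod4.
\end{equation}

For any $p$ put $\rho=wx^p/\psi(x)\in1+p\OO$ and $\delta=\frac1p\log\rho$.
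Then $\delta=\ell(T)+\ell(u)-\lambda$ belongs to $D\OO$ by
Lemma \ref{res}(3). Since $dz=\sum a_kx^{k-1}dx$ we have $a_k=\res x^{-k}$,
and Lemma \ref{res}(1) gives
\[w^k\psi(a_k)-a_{pk}=\res\bigl(x^{-pk}(\rho^k-1)\bigr).\]
If $p$ is odd then $\rho^k=\exp(pk\delta)\equiv1+pk\delta$ modulo $(pk)^2$,
and the result follows from Lemma \ref{res}(2).

If $p=2$ and $k$ is even then
$\rho^k=\exp(2k\delta)\equiv1+2k\delta+2k^2\delta^2$ modulo $(2k)^2$. The
term $2k\delta$ is treated as before. The last term contributes nothing,
because
\[\res(x^{-2k}\delta^2)\equiv\res\psi(x^{-k}\delta)
=\psi(\res(x^{-k}\delta))\equiv0\mod2.\]
If $p=2$ and $k$ is odd then $\rho^k-1\equiv2Dx/x$ modulo $4$ by
(\ref{two}), and $\res(x^{-2k-1}Dx)=0$.
\end{proof}

\begin{rem}
For $w=1$ these congruences say that $\sum a_kx^k/k^2$ is, at $p$, a
$2$-function in the sense of Schwarz, Vologodsky and Walcher \cite{SVW}. They
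use a similar residue calculation to show that $2$-functions are preserved
by framing.
\end{rem}

\section{$\EE_4$-maps via congruences}
In this section $E$ is a commutative $S$-algebra satisfying the following
condition:

$(R)$ The ring $E_*$ is even and torsion free, and for every prime $p$
multiplication by $v_1$ is injective on $E_*/p$.

Examples are $MU$, $MU_{(p)}$, connective $K$-theory, and all even Landweber
exact commutative $S$-algebras. Let $R_p$ be the $p$-completion of
$K\wedge E$ and $A_p=\pi_0R_p$. The map $E\rightarrow R_p$ sends each
$E_{2k}$ to $A_p$.

\begin{lem}\label{pure}
The homotopy of $R_p$ is even and torsion free, and
$E_{2k}/p^r\rightarrow A_p/p^r$ is injective for all $k$ and $r$.
\end{lem}
\begin{proof}
Choose an orientation of $E$. Since $K$ is Landweber exact, $K_*MU$ is flat
over $MU_*$ and $K_*E=K_*MU\otimes_{MU_*}E_*$. This proves the first claim.
Over an algebraically closed field every formal group law of height one is
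isomorphic to the multiplicative one, so $K_*MU/p$ is faithfully flat over
$v_1^{-1}MU_*/p$. Hence both maps
$E_*/p\rightarrow v_1^{-1}E_*/p\rightarrow K_*E/p$ are injective. The case
of $p^r$ follows by induction.
\end{proof}

In particular Theorem \ref{rezk} applies to $R_p$, and $A_p$ has a lift of
Frobenius $\psi$.

\begin{defi}
An operation $f\in Mult(MU,E)$ is called admissible if for every prime $p$
there is a $w\in1+pA_p$ such that
\[a_{pk}(f)\equiv w^k\psi(a_k(f))\mod(pk)^2A_p\qquad\text{for all }k\geq1.\]
\end{defi}

If $p$ is invertible in $E_*$ then $A_p=0$ and there is no condition at $p$.

\begin{theorem}\label{four}
For $f\in Mult(MU,E)$ the following are equivalent:
\begin{enumerate}
\item $f$ lifts to an $\EE_3$-map;
\item $f$ lifts to an $\EE_4$-map;
\item $f$ is admissible.
\end{enumerate}
\end{theorem}

The proof needs three lemmas. The idea of testing an orientation with
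Rezk's logarithm, used in the first of them, comes from Ando, Hopkins and
Rezk \cite{AHR}.

\begin{lem}\label{nec}
An $\EE_3$-map $f:MU\rightarrow E$ is admissible.
\end{lem}
\begin{proof}
Fix $p$ and regard $f$ and $\tau$ as maps to $R_p$. By Theorem \ref{thom}
their quotient is a triple loop map $BU\rightarrow SL_1R_p$. Its restriction
to $\CP^\infty$ is $u=x_f/T$, where $T=q-1$. The composite
$\ell\circ(f/\tau):BU\rightarrow\Omega^\infty R_p$ is again a triple loop
map. Its double delooping is thus an $H$-map, that is, a primitive class
$\Phi\in R_p^2(BSU)$.

Rationally a primitive class has the form $\sum_{k\geq2}h_kch_k$. Put
$H=\sum_{k\geq2}h_kz^k/k!$. The value of $\Phi$ on the virtual bundle
$(q_1-1)(q_2-1)$ over $\CP^\infty\times\CP^\infty$ is
\[H(q_1q_2)-H(q_1)-H(q_2),\]
so this series lies in $A_p[[T_1,T_2]]$. Its coefficient of $T_2$ is
$(DH)(q_1)$. On the other hand, the restriction of the bundle to
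$\CP^\infty\wedge\CP^1$ is adjoint to the inclusion
$\CP^\infty\rightarrow BU=\Omega^2BSU$. So the same coefficient is the
restriction of $\ell\circ(f/\tau)$ to $\CP^\infty$. By Theorem \ref{rezk}
this is the series $\ell(u)$ of Section 3. Lemma \ref{cocycle} now gives
$\ell(u)=DH=\lambda+DG$, and we conclude by (\ref{log}) and
Proposition \ref{cong}.
\end{proof}

For $n\geq2$ put $d(n)=n/p$ if $n$ is a power of a prime $p$, and $d(n)=n$
otherwise.

\begin{lem}\label{div}
If $f$ and $g$ are admissible and $x_f\equiv x_g+cx_g^n$ modulo $x_g^{n+1}$,
then $c\in d(n)E_{2n-2}$.
\end{lem}
\begin{proof}
By (\ref{log}) we have $a_k(f)=a_k(g)$ for $k<n$; denote this element by
$a_k$. We also have $a_n(g)-a_n(f)=nc$. Let $n=pm$ with $p$ prime and let
$p^r$ be the largest power of $p$ dividing $n$. If $w_f$ and $w_g$ are as in
the definition of admissibility, then
\[nc\equiv(w_g^m-w_f^m)\psi(a_m)\mod p^{2r}A_p.\]
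The congruences show by induction that $a_{p^i}(f)\equiv1$ modulo $p$, so
these elements are units. Comparing the congruences for $f$ and $g$ with
$k=p^{s-1}$ we obtain
\[w_f^{p^{s-1}}\equiv w_g^{p^{s-1}}\mod p^{2s}\qquad
\text{whenever }p\leq p^s<n.\]
If $n\neq p^r$ we take $s=r$ and find $w_f^m\equiv w_g^m$ modulo $p^{2r}$.
Hence $c\in p^rA_p$. If $n=p^r$ and $r\geq2$ we take $s=r-1$ and raise to
the $p$th power. This gives $w_f^m\equiv w_g^m$ modulo $p^{2r-1}$, so
$c\in p^{r-1}A_p$. For $n=p$ there is nothing to prove. By Lemma \ref{pure}
the same divisibilities hold in $E_{2n-2}$.
\end{proof}

The next lemma uses the obstruction theory by which $\EE_4$-maps are
constructed in \cite{CM}; see also \cite{Cra}.

\begin{lem}\label{real}
Let $n\geq2$, $c\in d(n)E_{2n-2}$, and let $x$ be an orientation of $E$.
There is a based map
$\BUsix\rightarrow\Omega^\infty\Sigma^4\tau_{\geq2n-2}gl_1E$ whose fourfold
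loop map, restricted to $\CP^\infty$, gives a unit congruent to $1+cx^{n-1}$
modulo $x^n$.
\end{lem}
\begin{proof}
Every class in $H^{2n+2}(\BUsix;E_{2n-2})$ lifts to such a map, since the
obstructions lie in odd cohomology groups of $\BUsix$. It is therefore
enough to find a class in $H^{2n+2}(\BUsix;\ZZ)$ which restricts to $d(n)$
times a generator on $S^4\wedge\CP^\infty$.

On $S^4\wedge\CP^\infty$ products vanish, $ch_{n+1}$ is $1/(n-1)!$ times a
generator, and $c_{n+1}=\pm n!\,ch_{n+1}$. So the Chern class $c_{n+1}$
restricts to $n$ times a generator. This suffices unless $n=p^r$.

Modulo decomposables the Steenrod operations in $H^*(BU;\FF_p)$ satisfy
$P^jc_m=\binom{m-1}{j}c_{m+j(p-1)}$, where $P^j=Sq^{2j}$ for $p=2$. Hence
$P^{p^{r-1}}\cdots P^pP^1c_2$ equals $c_{p^r+1}$ modulo decomposables. As
$c_2$ vanishes on $\BUsix$, the sum of $c_{p^r+1}$ and some decomposable
integral class is divisible by $p$ on $\BUsix$. The quotient is the class we
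need.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
Clearly (2) implies (1), and (1) implies (3) by Lemma \ref{nec}. Let $f$ be
admissible. We construct $\EE_4$-maps $g_n$ with $x_{g_n}\equiv x_f$ modulo
$x_f^{n+1}$. For $g_1$ take any $\EE_4$-map; one exists by
Theorem \ref{thom}. Given $g=g_{n-1}$, write
$x_f\equiv x_g+cx_g^n$ modulo $x_g^{n+1}$. The map $g$ is admissible by
Lemma \ref{nec}, so $d(n)$ divides $c$ by Lemma \ref{div}. We put
$g_n=g\cdot\gamma_n$, where $\gamma_n$ is the fourfold loop map given by
Lemma \ref{real}.

The connectivity of the spectra $\tau_{\geq2n-2}gl_1E$ tends to infinity, so
their wedge is equivalent to their product. Thus the infinite product
$\gamma=\gamma_2\gamma_3\cdots$ is defined as a fourfold loop map
$BU\rightarrow SL_1E$, and it agrees with $\gamma_2\cdots\gamma_n$ on
$\CP^{n-1}$. The $\EE_4$-map $g_1\cdot\gamma$ has orientation $x_f$ and is
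therefore a lift of $f$.
\end{proof}

\begin{rem}
Comparing with the identity in Lemma \ref{div} we see that the operation
$x\mapsto x+cx^4$ on $MU$ has no $\EE_3$-lift if $c\notin2MU_6$. So $n=2$ is
the largest value for which all operations lift.
\end{rem}

The lifts can be made canonical in the same way as in \cite{Laz}. Call an
$\EE_3$-map $\QQ$-preferred if its rationalization comes from an
$\EE_\infty$-map.

\begin{cor}
The image of $[MU,MU]_3\rightarrow Mult(MU,MU)$ is the set of admissible
operations. Each of them has a unique $\QQ$-preferred lift, and these lifts
are compatible with composition.
\end{cor}
\begin{proof}
By Theorem \ref{thom} the set $[MU,MU]_n$ is the reduced cohomology group
$(sl_1MU)^n(B^nBU)$. After rationalizing the target this becomes
$\prod_{k\geq1}H^{2k+n}(B^nBU;MU_{2k}\otimes\QQ)$, where the
$\EE_\infty$-maps give exactly the primitive classes. Looping makes every
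class primitive, so an $\EE_4$-lift is $\QQ$-preferred as an $\EE_3$-map.

A primitive class is determined by its effect on homotopy groups, and hence,
by (\ref{pi}), by the underlying operation. For uniqueness it remains to see
that rationalization is injective when $n=3$. The integral homology of
$B^3BU$ is an exterior algebra, because that of $BSU$ is polynomial. So the
Atiyah-Hirzebruch spectral sequence for $sl_1MU$ has a torsion free
$E_2$-term. It embeds in the rational one and collapses, which gives
injectivity. The last claim follows from uniqueness, since a composite of
$\QQ$-preferred maps is $\QQ$-preferred.
\end{proof}

\section{Commutative self-maps of $MU$}
We now turn to $n=\infty$. It is essential here that $MU$ is not localized,
since we shall use infinitely many primes. Identify $H_*(MU;\ZZ)$ with
$H_*(BU;\ZZ)=\ZZ[b_1,b_2,\ldots]$ by the Thom isomorphism. Let $N_k$ be the
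$k$th Newton polynomial in the $b_i$. It generates the primitives of degree
$2k$ and equals $\pm kb_k$ modulo decomposables. In
$H_*(MU;\QQ)=MU_*\otimes\QQ$ we have $\beta_k(id)=\pm(k-1)!N_k$. For a map of
spectra $\theta:bu\rightarrow bu$ let $\theta_k\in\ZZ$ be its degree on
$\pi_{2k}$. The Bernoulli numbers are denoted by $\mathsf B_k$.

\begin{theorem}\label{infty}
An operation $f\in Mult(MU,MU)$ lifts to an $\EE_\infty$-map if and only if
there is a map $\theta:bu\rightarrow bu$ such that $f_*N_k=\theta_kN_k$ for
all $k$. A given $\theta$ corresponds to such an operation if and only if
\begin{equation}\label{bern}
(\theta_k-1)\mathsf B_k/k\in\ZZ\qquad\text{for all even }k>0.
\end{equation}
\end{theorem}

\begin{lem}\label{lin}
If $f:MU\rightarrow MU$ is an $\EE_\infty$-map then $f_*N_k$ is a multiple of
$N_k$ for every $k$.
\end{lem}
\begin{proof}
We may assume that $k\geq2$. Write
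\[f_*N_k=\mu_kN_k+\sum_Ie_IN_{i_1}\cdots N_{i_s},\]
where $I=(i_1,\ldots,i_s)$ runs through the partitions of $k$ with $s\geq2$.
The coefficients lie in $\ZZ[1/k!]$. Take a prime $p>k+1$. The Thom
isomorphism preserves Dyer-Lashof operations \cite[IX.7]{LMS}, and by Kochman
\cite{Koc}
\[Q^rN_i=\pm\binom{r-1}{i-1}N_{i+r(p-1)}\quad\text{in }H_*(BU;\FF_p).\]
In particular $Q^{p+1}N_k=0$, and so $Q^{p+1}f_*N_k=0$. Put
$X_{i,r}=Q^rN_i$. The Cartan formula gives
\begin{equation}\label{cartan}
\sum_Ie_I\sum X_{i_1,r_1}\cdots X_{i_s,r_s}=0,
\end{equation}
where the inner sum is over all $r_j\geq i_j$ with $r_1+\cdots+r_s=p+1$. This
sum is not empty, and $r_j\leq p$ because $s\geq2$.

The elements $X_{i,r}$ with $1\leq i<k$ and $i\leq r\leq p$ are
algebraically independent. Indeed $X_{i,i}=N_i^p$, while the others are
nonzero multiples of classes $N_m$ whose indices $m=i+r(p-1)$ are distinct,
greater than $k$ and prime to $p$; and the $N_m$ with $m$ prime to $p$ are
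part of a system of polynomial generators. A monomial in (\ref{cartan})
determines $I$, and its multiplicity in the inner sum divides $s!$, which is
prime to $p$. Hence $e_I\equiv0$ modulo $p$. This holds for all large $p$,
so $e_I=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{infty}]
Let $f$ be an $\EE_\infty$-map, so that $f_*N_k=\mu_kN_k$. Let $K'$ be the
trivial square-zero extension $K\vee K\epsilon$ of commutative $S$-algebras.
Then $gl_1K'\simeq gl_1K\times\tau_{\geq0}K$. Multiplying $\tau$ by the
canonical map from $bu$ to the second factor we get an $\EE_\infty$-map
$g:MU\rightarrow K'$. By (\ref{pi}) it has
$\beta_k(g)=\beta_k(\tau)+\epsilon$. Moreover
$\beta_k(g\circ f)=g_*f_*\beta_k(id)=\mu_k\beta_k(g)$. So the map of spectra
$(g\circ f)/\tau:bu\rightarrow gl_1K'$ sends the generator of $\pi_{2k}$ to
\[(\mu_k-1)\beta_k(\tau)+\mu_k\epsilon.\]
Its second component lifts to a map $\theta:bu\rightarrow bu$ with
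$\theta_k=\mu_k$.

Now let $f$ be any multiplicative operation with $f_*N_k=\theta_kN_k$. The
map $(\tau\circ f)/\tau:BU\rightarrow SL_1K$ is still defined as a map of
spaces, and (\ref{pi}) still holds. Thus $(\theta_k-1)\beta_k(\tau)$ is an
integer. Since $\beta_k(\tau)=\mathsf B_k/k$ for $k\geq2$, we obtain
(\ref{bern}).

An operation is determined by its effect on rational homology. So it remains
to realize each $\theta$ satisfying (\ref{bern}) by an $\EE_\infty$-map. Let
$J:bu\rightarrow\Sigma sl_1S$ be the $J$-homomorphism. We use the stable
Adams conjecture (\cite{Fri}, \cite{BK}): for distinct primes $p$ and $l$
the maps of spectra $J\circ\psi^l$ and $J$ are homotopic after
$p$-completion.

The ring of self-maps of $bu^\wedge_p$ is the completed group ring
$\ZZ_p[[\ZZ_p^\times]]$ on the Adams operations. The augmentation of $\theta$
in this ring is the limit of $\theta_k$ for $k=2(p-1)p^r$ and
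$r\rightarrow\infty$. By (\ref{bern}) and von Staudt's theorem this limit is
$1$. The augmentation ideal is generated by finitely many elements
$\psi^l-1$ with $l$ prime. Hence $J\circ(\theta-1)$ is null after
$p$-completion. The spectrum $\Sigma sl_1S$ has finite homotopy groups, so it
is the product of its completions, and $J\circ\theta\simeq J$. Passing to
Thom spectra gives an $\EE_\infty$-self-map of $MU$ which acts on homology as
$\Omega^\infty\theta$ does. The class $N_k$ is rationally spherical in $BU$,
so it is multiplied by $\theta_k$.
\end{proof}

\begin{rem}
The last step is the usual construction of Adams operations on $MU_{(p)}$, as
in \cite[Section 5]{BHLS}. The point of the theorem is that integrally there
are no other examples. In particular any two operations on $MU$ which lift
to $\EE_\infty$-maps commute.
\end{rem}

\section{Splitting off the Brown-Peterson spectrum}
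Fix a prime $p$ and write $M=MU_{(p)}$. Recall from \cite{Qui} that Quillen's
idempotent $e:M\rightarrow M$ fixes $[\CP^{k-1}]$ if $k$ is a power of $p$
and annihilates it otherwise.

\begin{theorem}\label{BP}
\begin{enumerate}
\item Quillen's idempotent lifts to an $\EE_4$-map. The associated maps
$BP\rightarrow M\rightarrow BP$ make $BP$ a retract of $M$ in the category of
$\EE_4$-ring spectra.
\item If $Y$ is an $\EE_5$-ring spectrum whose underlying spectrum is $BP$,
then there is no $\EE_5$-map $Y\rightarrow M$.
\end{enumerate}
Thus $BP$ is an $\EE_n$-retract of $MU_{(p)}$ if and only if $n\leq4$.
\end{theorem}

\begin{proof}[Proof of (1)]
The localization map $MU\rightarrow M$ is an $\EE_\infty$-map, so it
satisfies the congruences at $p$ for some $w$. Then $e$ satisfies them with
the same $w$: if $k$ is a power of $p$ the congruence is unchanged, and
otherwise both of its sides are zero. There is no condition at the other
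primes. By Theorem \ref{four} the operation $e$ lifts to an $\EE_4$-map
$MU\rightarrow M$, and hence to an $\EE_4$-map $\tilde e:M\rightarrow M$.

Form the homotopy limit and the homotopy colimit of the iterates of
$\tilde e$ in $\EE_4$-ring spectra. Both are computed in spectra, both have
homotopy groups $e_*M_*=BP_*$, and the composite
\[\operatorname{holim}M\rightarrow M\rightarrow\operatorname{hocolim}M\]
is an equivalence. This gives the retraction. The corresponding idempotent of
$M$ induces $e_*$ on homotopy groups, so its underlying operation is $e$.
\end{proof}

For the second part we shall find a nilpotent class in the fourfold bar
construction of $Y$ which has nonzero image in a polynomial ring. The next
two lemmas are essentially the calculation of Basterra and Mandell
\cite{BM2}. We include proofs because we need to know the primitive elements.

\begin{lem}\label{btwo}
Let $C$ be an augmented $\EE_3$-algebra over $H\FF_p$ such that $\pi_*C$ is a
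polynomial algebra of finite type on classes $t_i$ of positive even degrees.
Then $\pi_*B^2C$ has a filtration whose associated graded Hopf algebra is the
divided power algebra on the classes $\sigma^2t_i$. These classes form a
basis for the primitives of $\pi_*B^2C$.
\end{lem}
\begin{proof}
The spectral sequence for $\pi_*BC$ starts with the exterior algebra on the
$\sigma t_i$. These have filtration one, so it collapses. The leading term
of a primitive is primitive, so all primitives of $\pi_*BC$ have odd degree.
The algebra $\pi_*BC$ is graded commutative, and $(\sigma t_i)^2=0$ even for
$p=2$, since this element is then a primitive of even degree. So $\pi_*BC$ is
exterior. The spectral sequence for $\pi_*B^2C$ starts with the divided power
algebra on the $\sigma^2t_i$ and collapses because it is even. The claim
about primitives follows by taking leading terms once more.
\end{proof}

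Suppose now that $g:Y\rightarrow M$ is an $\EE_5$-map. It makes
$C=M\wedge Y$ an augmented $\EE_5$-algebra over $M$. Put
$\bar C=H\FF_p\wedge_MC=H\FF_p\wedge Y$. The $\EE_5$-map
$Y\rightarrow M\rightarrow H\FF_p$ identifies $\pi_*\bar C$ with the
subalgebra $\FF_p[t_1,t_2,\ldots]$ of the dual Steenrod algebra. Here $t_i$,
of degree $2p^i-2$, is the conjugate Milnor generator for odd $p$ and its
square for $p=2$. By Steinberger \cite[III.2]{BMMS} we have
$Q^{p^i}t_i=t_{i+1}$.

\begin{lem}\label{bfour}
The Hopf algebras $\pi_*B^2\bar C$ and $\pi_*B^4\bar C$ are concentrated in
even degrees. The nonzero primitives of $\pi_*B^4\bar C$ have degrees
$2p^i+2$ with $i\geq1$.
\end{lem}
\begin{proof}
By Lemma \ref{btwo} the commutative Hopf algebra $\pi_*B^2\bar C$ is even and
has one primitive $\sigma^2t_i$ in each degree $2p^i$. By Theorem \ref{bar}
we have $(\sigma^2t_i)^p=\pm\sigma^2t_{i+1}\neq0$. A nonzero element of least
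degree in the kernel of the $p$th power map would be primitive, so this map
is injective. Borel's theorem now shows that $\pi_*B^2\bar C$ is polynomial.
Its Poincar\'e series is $\prod_{i\geq1}(1-s^{2p^i})^{-1}$, so it has one
generator in each degree $2p^i$ and no others. It remains to apply
Lemma \ref{btwo} to the $\EE_3$-algebra $B^2\bar C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BP}(2)]
The $M$-modules $B^2C$ and $B^4C$ are connective and of finite type. By
Lemma \ref{bfour} their minimal cell structures have only even cells, so they
are free. Let $V=\FF_p[v]$ with $v$ of degree $2p^2-2$. Let
$M_*\rightarrow V$ classify the Honda formal group law $F$ of height two, for
which
\begin{equation}\label{honda}
x+_Fy\equiv x+y-v\,\frac{(x+y)^{p^2}-x^{p^2}-y^{p^2}}{p}\mod v^2.
\end{equation}
Put $\Gamma_j=V\otimes_{M_*}\pi_*B^jC$ for $j=2,4$. These Hopf algebras are
free over $V$, and $\Gamma_j/v=\pi_*B^j\bar C$. Also put
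$W=V\otimes_{M_*}M_*BU=V[b_1,b_2,\ldots]$.

The map $g$ and the Thom isomorphism give a map of augmented
$\EE_5$-algebras $C\rightarrow M\wedge BU_+$. Apply $B^2$ and compose with the
infinite loop map $B^2BU=BSU\rightarrow BU$. This gives a map of augmented
$\EE_3$-algebras $B^2C\rightarrow M\wedge BU_+$. Doing the same again gives a
map of $\EE_1$-algebras $B^4C\rightarrow M\wedge BU_+$. We obtain ring
homomorphisms
\[\kappa_2:\Gamma_2\rightarrow W,\qquad\kappa_4:\Gamma_4\rightarrow W,
\qquad\text{with}\quad\kappa_4\circ\sigma^2=\omega\circ\kappa_2,\]
where $\omega$ is induced on the augmentation ideal of $W$ by the Bott map
$S^2\wedge BU\rightarrow BU$. The map $\omega$ annihilates products, and
$\langle c_{i+1},\omega(b_i)\rangle=\pm1$. So the classes $\omega(b_i)$ are
linearly independent modulo $v$, hence over $V$. Therefore $\omega$ is
injective on the indecomposables of $W$.

{\it Step 1: there is a class $s\in\Gamma_2$ of degree $2p^2$ with
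$\kappa_4(\sigma^2s)\neq0$.} The $V$-linear dual of $W$ is the ring
$V[[c_1,c_2,\ldots]]$ of symmetric series in the Chern roots $x_i$. Consider
the integral symmetric polynomial
\[\alpha=\frac1p\Bigl(\bigl(\sum x_i\bigr)^p-\sum x_i^p\Bigr),\]
which equals $\pm c_p$ modulo decomposables. We have
$(\sum x_i)^{p^2}\equiv(\sum x_i^p)^p\equiv\sum x_i^{p^2}+p\alpha^p$ modulo
$p^2$. So by (\ref{honda}) the first Chern class of the determinant is
\begin{equation}\label{det}
c_1(\det)=x_1+_Fx_2+_F\cdots\equiv c_1-v\alpha^p\mod v^2.
\end{equation}

The image of $H_*(M;\FF_p)$ in the dual Steenrod algebra is
$\FF_p[t_1,t_2,\ldots]$, and $g_*t_1$ maps to $t_1$. Hence $g_*t_1$ is
indecomposable. It follows that modulo $v$ the class $\kappa_2(\sigma^2t_1)$
is a nonzero multiple of $\omega(b_{p-1})$, on which $\alpha$ does not vanish.
Choose $s$ in the augmentation ideal of $\Gamma_2$ whose reduction modulo $v$
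represents the $p$th divided power of $\sigma^2t_1$. Modulo $v$ its $p$-fold
reduced diagonal is $(\sigma^2t_1)^{\otimes p}$. Therefore
$\langle\alpha^p,\kappa_2(s)\rangle$ is a nonzero element of $\FF_p$.

The class $\kappa_2(s)$ comes from $BSU$, so $c_1(\det)$ vanishes on it. By
(\ref{det}) we get
\[\langle c_1,\kappa_2(s)\rangle=v\,\langle\alpha^p,\kappa_2(s)\rangle\neq0.\]
The class $c_1$ is primitive and so vanishes on decomposables. Thus
$\kappa_2(s)$ is nonzero in the indecomposables of $W$, and
$\kappa_4(\sigma^2s)=\omega(\kappa_2(s))\neq0$.

{\it Step 2: the class $y=\sigma^2s\in\Gamma_4$ satisfies $y^p=0$.} The
element $y$ is primitive of degree $2p^2+2$, so $y^p$ is primitive of degree
$2p^3+2p$. Suppose that it is nonzero and write $y^p=v^my'$ with $y'$ not
divisible by $v$. Since $\Gamma_4$ is free over $V$, the element $y'$ is
primitive and reduces to a nonzero primitive of $\pi_*B^4\bar C$. By
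Lemma \ref{bfour},
\[p^3+p\equiv p^i+1\mod p^2-1\]
for some $i$. The left side is congruent to $2p$ and the right side to $2$ or
$p+1$. So $p^2-1$ divides $2(p-1)$ or $p-1$, which is impossible. Hence
$y^p=0$.

The two steps show that $\kappa_4(y)$ is a nonzero nilpotent element of the
polynomial ring $W$. This contradiction proves the theorem.
\end{proof}

\begin{rem}
Upper bounds for the coherence of $p$-typical orientations were obtained by
Johnson and Noel \cite{JN}, Carmeli and Luecke \cite{CL} and Sukarto
\cite{Suk}. In particular it follows from \cite{CL} that Quillen's idempotent
is not an $\EE_5$-map for $p=2$. Theorem \ref{BP}(2) applies to all primes
and to all splittings, whether $p$-typical or not. It does not bound the
coherence of $BP$ itself, or of maps $MU\rightarrow BP$.
\end{rem}

\end{document}
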